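\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\DG}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\z}{\zeta}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dvg}{div}

\begin{document}
\title[Harnack's inequality for parabolic quasi-minimizers]{The Sharp Range of Harnack's Inequality for Parabolic Quasi-Minimizers and De Giorgi Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quasi-minimizers and De Giorgi classes of the parabolic $p$-Laplacian for all $1<p<\infty$. Bounded ones are locally H\"older continuous, and for $p\ge2$ the non-negative ones satisfy the intrinsic Harnack inequality. For $p<2$ we prove that this inequality holds for $Q$-quasi-minimizers if and only if $Q<Q_*(N,p)$, and we compute $Q_*$. It is finite whenever $N\ge2$. Hence the theorem of DiBenedetto and Trudinger has no analogue in the singular range, even above the critical exponent $2N/(N+1)$. We also show that for $p<2$ energy inequalities written on concentric cubes do not imply continuity.
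\end{abstract}
\maketitle

\section{Introduction}
Let $p>1$ and $Q\ge1$. Parabolic $Q$-quasi-minimizers in an open set $E\subset\rr^N\times\rr$ are the functions $u$ of locally finite energy such that
\begin{equation}\label{qm}
p\iint_E u\,\vp_t\dd x\dd t+\iint_{\supp\vp}|Du|^p\dd x\dd t\le Q\iint_{\supp\vp}|Du+D\vp|^p\dd x\dd t
\end{equation}
for all $\vp\in C_0^\infty(E)$. For $Q=1$ this is the equation $u_t=\Delta_pu$. For $Q>1$ there is no equation and no comparison principle. The notion is due to Wieser \cite{Wi} and extends the elliptic one of Giaquinta and Giusti \cite{GG}. In the elliptic theory the size of $Q$ affects only the constants in the basic interior estimates. Quasi-minimizers belong to De Giorgi classes, and DiBenedetto and Trudinger \cite{DT} proved Harnack's inequality in every such class.

The same is true in the parabolic theory for $p=2$ (cf.\ \cite{LSU,Wa,KMMP}). It is also true for the De Giorgi classes of order $p$ studied by Gianazza and Vespri \cite{GV} and by Liao \cite{L}. In these classes every term of the energy inequality has degree $p$, whereas \eqref{qm} and the parabolic $p$-Laplacian mix the degrees $2$ and $p$. For equations of $p$-Laplace type with measurable coefficients, bounded solutions are H\"older continuous for all $p>1$ (cf.\ \cite{DB}). An intrinsic Harnack inequality was proved by DiBenedetto, Gianazza and Vespri for $p>2$ in \cite{DGV1} and for $\frac{2N}{N+1}<p<2$ in \cite{DGV2}. It fails for smaller $p$. Without an equation, H\"older continuity is known for $p\ge2$ (cf.\ \cite{Z,MS}). To our knowledge, H\"older continuity for $p<2$ and Harnack's inequality for $p\ne2$ have not been settled in this generality.

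Our main result, Theorem~\ref{T:sing}, is that for $p<2$ the validity of Harnack's inequality depends on $Q$. If $N\ge2$ and $\frac{2N}{N+1}<p<2$, it holds for $Q$-quasi-minimizers if and only if
\begin{equation}\label{Qstar}
Q<Q_*=\frac1{p-d_*}\Big(\frac{p-1}{d_*}\Big)^{p-1},\qquad\text{where } d_*=\frac{(2-p)(N-p)}p .
\end{equation}
For instance, $Q_*=3\sqrt3/4$ when $N=2$ and $p=3/2$. The threshold tends to $1$ as $p\downarrow\frac{2N}{N+1}$ and to $\infty$ as $p\uparrow2$. The classical critical exponent is thus the endpoint $Q=1$ of a critical curve.

In Section~\ref{S:2} we derive energy estimates by averaging \eqref{qm} over a family of variations. One of them replaces conservation of mass and is the source of the number $Q_*$. Sections~\ref{S:3} and \ref{S:4} establish the expansion of positivity in De Giorgi classes. They adapt the method of \cite{DGV1,DGV2,DGV3}, whose change of variables turns out to need only the energy inequality. In Section~\ref{S:5} we prove H\"older continuity for all $p>1$, and show that it fails for $p<2$ if the classes are defined by cubes as in \cite{LSU,L}. In Section~\ref{S:6} we prove Harnack's inequality for $p\ge2$, a weak Harnack inequality for $p<2$, and both directions of \eqref{Qstar}.

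\subsection{Notations and Definitions}
We write $K_\rho(y)=\{x:|x-y|_\infty<\rho\}$ and $K_\rho=K_\rho(0)$. All functions $u$ belong to
\begin{equation}\label{space}
C\big([t_1,t_2];L^2(K)\big)\cap L^p\big(t_1,t_2;W^{1,p}(K)\big)
\end{equation}
for every cylinder $K\times[t_1,t_2]\Subset E$. In particular, a bound valid a.e.\ in a cylinder is valid a.e.\ on each of its time slices.

We say that $u$ belongs to the De Giorgi class $\DG^\pm_p(E,\gamma)$ if, for every $k\in\rr$, the truncation $v=(u-k)_\pm$ satisfies
\begin{equation}\label{dg}
\int_K v^2\z^p\dd x\Big|_{t_1}^{t_2}+\frac1\gamma\int_{t_1}^{t_2}\!\!\int_K|Dv|^p\z^p\dd x\dd t\le\gamma\int_{t_1}^{t_2}\!\!\int_Kv^p|D\z|^p\dd x\dd t
\end{equation}
for all such cylinders and all Lipschitz functions $\z=\z(x)\ge0$ vanishing outside $K$. We set $\DG_p=\DG_p^+\cap\DG_p^-$. This is the usual energy estimate for equations of $p$-Laplace type. It is a differential inequality in $t$, so it may be multiplied by a cutoff function of time.

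Both \eqref{qm} and $\DG_p$ are invariant under adding constants, under $u\mapsto-u$, and under
\begin{equation}\label{scal}
u\mapsto M^{-1}u(y+\rho x,\,s+\theta t),\qquad \theta=M^{2-p}\rho^p .
\end{equation}
The letter $\theta$ always has this meaning. The \emph{data} are $N$, $p$, and $\gamma$ or $Q$. Generic positive constants $C$, $c$ depend only on the data and on the parameters fixed in the statement at hand.

For $0\le d\le p-1$ put
\[
\mathcal Q(d)=\frac1{p-d}\Big(\frac{p-1}d\Big)^{p-1}.
\]
This function decreases strictly from $\mathcal Q(0)=\infty$ to $\mathcal Q(p-1)=1$. For $p<2$, with $d_*$ as in \eqref{Qstar}, we have $d_*<p-1$ if and only if $p>\frac{2N}{N+1}$. We complete the definition $Q_*=\mathcal Q(d_*)$ by setting
\[
Q_*=1\quad\text{if } p\le\tfrac{2N}{N+1},\qquad Q_*=\infty\quad\text{if }N=1 .
\]

\section{Energy Estimates for Quasi-Minimizers}\label{S:2}
In this section $u$ is a $Q$-quasi-minimizer and $Z=K\times(t_1,t_2)\Subset E$.

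\begin{lemma}\label{L:var}
There is $\bA\in L^{p/(p-1)}(Z;\rr^N)$ with $u_t=\dvg\bA$ in $Z$. For all $\vp\in L^p(t_1,t_2;W^{1,p}_0(K))$,
\begin{equation}\label{var}
p\iint_Z\bA\cdot D\vp\dd x\dd t+\iint_{[\vp\ne0]}|Du|^p\dd x\dd t\le Q\iint_{[\vp\ne0]}|Du+D\vp|^p\dd x\dd t .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{qm} for $\pm\vp$, the functional $\vp\mapsto\iint u\vp_t$ is bounded on $\{\vp\in C_0^\infty(Z):\|D\vp\|_p=1\}$. The Hahn--Banach theorem gives $\bA$ with $\iint u\vp_t=\iint\bA\cdot D\vp$.

For a general $\vp$, take $\vp_j\in C_0^\infty(Z)$ converging to $\vp$ in norm and a.e. Let $T_\eps$ be a smooth function which vanishes exactly on $[-\eps,\eps]$, with $0\le T_\eps'\le1$ and $T_\eps'(z)=1$ for $|z|\ge2\eps$. Choose $\eps$ so that $[|\vp|=\eps]$ is a null set. Then the characteristic function of $\supp T_\eps(\vp_j)$ converges a.e.\ to that of $[|\vp|>\eps]$. Use $T_\eps(\vp_j)$ in \eqref{qm}, and let first $j\to\infty$ and then $\eps\to0$.
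\end{proof}

Mollifying $u_t=\dvg\bA$ gives the following chain rule. Suppose that $H(z,x,t)$ vanishes for $x$ near $\partial K$, that $H_z$ is Lipschitz in $(z,x)$, and that $H_t$ is bounded and continuous in $z$. Then $t\mapsto\int_KH(u,x,t)\dd x$ is absolutely continuous, and
\begin{equation}\label{chain}
\frac{\mathrm d}{\mathrm dt}\int_KH(u,x,t)\dd x=\int_KH_t(u,x,t)\dd x-\int_K\bA\cdot D\big[H_z(u,x,t)\big]\dd x .
\end{equation}
By \eqref{space}, the same holds for $H=(z-k)_\pm^2\z^p(x)$.

\begin{proposition}\label{P:member}
Every $Q$-quasi-minimizer belongs to $\DG_p(E,\gamma)$ with $\gamma=\gamma(p,Q)$.
\end{proposition}
\begin{proof}
After enlarging $K$ slightly, we may assume that $\z$ has compact support in $K$. Let $v=(u-k)_\pm$, $\eps=(2^{p+1}pQ)^{-1}$ and $g(z)=\min\{(z-1)_+/\eps,1\}$. For $\lambda>0$ put $\vp_\lambda=\mp g(\lambda\z)v$. On the set $[\vp_\lambda\ne0]=[v>0]\cap[\lambda\z>1]$ we have
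\[
|Du+D\vp_\lambda|^p\le2^p\big(|Dv|^p+\eps^{-p}\lambda^pv^p|D\z|^p\big)\chi_{[\lambda\z<1+\eps]} .
\]
Insert $\vp_\lambda$ in \eqref{var} and integrate against $\lambda^{-p-1}\dd\lambda$. This is legitimate because $\vp_\lambda=0$ for small $\lambda$ and $\|D\vp_\lambda\|_p=O(\lambda)$ for large $\lambda$. Since $\int_0^\infty g(\lambda\z)\lambda^{-p-1}\dd\lambda=c_1\z^p$ with $c_1=c_1(p,Q)>0$, we obtain
\[
\mp pc_1\iint\bA\cdot D(v\z^p)+\Big(\frac1p-2^pQ\eps\Big)\iint|Dv|^p\z^p\le2^pQ\eps^{1-p}\iint v^p|D\z|^p .
\]
The bracket equals $\frac1{2p}$. By \eqref{chain}, the first term is $\frac12pc_1\int v^2\z^p\dd x\big|_{t_1}^{t_2}$.
\end{proof}

\subsection{Estimates with Negative Powers}
The next estimate keeps track of the exact value of $Q$.

\begin{proposition}\label{P:power}
Let $0\le d<p-1$ and $Q<\mathcal Q(d)$. There is $\omega=\omega(p,Q,d)>0$ such that the following holds with
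\[
F_k(z)=k^{1-p+d}\big[(z/k)^{1-p+d}-(z/k)^\omega\big]_+ .
\]
Suppose $\inf_Zu>0$. Let $k=k(t)>0$ and $\z=\z(x,t)\ge0$ be Lipschitz on $\overline Z$, with $\z=0$ near $\partial K$. Then for a.e.\ $t$,
\begin{equation}\label{power}
-\int_K\bA\cdot D\big[F_k(u)\z^p\big]\dd x\ge c\int_{[u<k]}u^{d-p}|Du|^p\z^p\dd x-C\int_{[u<k]}u^d|D\z|^p\dd x ,
\end{equation}
where $c$ and $C$ depend only on $p$, $Q$ and $d$.
\end{proposition}
\begin{proof}
Put $m=p-d\in(1,p]$, $a=(Qm)^{-1/(p-1)}\in(0,1)$ and $\eta=\z^{p/m}$. The assumption $Q<\mathcal Q(d)$ is equivalent to $d<(p-1)a$. For $\lambda>0$ let
\[
\vp_\lambda=\big(\min\{(\lambda\eta)^{1-a}u^a,\,k\}-u\big)_+ .
\]
Then $[\vp_\lambda\ne0]=[u<k]\cap[u<\lambda\eta]$, and on this set
\[
|Du+D\vp_\lambda|\le\Big(\frac{\lambda\eta}u\Big)^{1-a}\Big(a|Du|+u\frac{|D\eta|}\eta\Big).
\]
Since $\inf u>0$, we again have $\vp_\lambda=0$ for small $\lambda$ and $\|D\vp_\lambda\|_p=O(\lambda)$ for large $\lambda$. Hence we may integrate \eqref{var} against $\lambda^{-m-1}\dd\lambda$. We compute
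\[
\int_{u/\eta}^\infty\frac{\dd\lambda}{\lambda^{m+1}}=\frac{\z^pu^{-m}}m,\qquad
\int_{u/\eta}^\infty\Big(\frac{\lambda\eta}u\Big)^{p(1-a)}\frac{\dd\lambda}{\lambda^{m+1}}=\frac{\z^pu^{-m}}{pa-d}.
\]
An integration by parts in $\lambda$ gives
\[
\int_0^\infty\vp_\lambda\frac{\dd\lambda}{\lambda^{m+1}}=c_2F_k(u)\z^p,\qquad c_2=\frac{1-a}{m(m+a-1)},\quad\omega=\frac{am}{1-a}.
\]
We may multiply $\vp_\lambda$ by the characteristic function of any time interval. Therefore, for a.e.\ $t$,
\[
-pc_2\int_K\bA\cdot D\big[F_k(u)\z^p\big]\dd x\ge\int_{[u<k]}u^{-m}\Big[\frac{|Du|^p\z^p}m-\frac Q{pa-d}\Big(a\z|Du|+\frac pmu|D\z|\Big)^p\Big]\dd x .
\]
Since $Qa^p=a/m$, we have
\[
\frac1m-\frac{Qa^p}{pa-d}=\frac{(p-1)a-d}{m(pa-d)}>0 .
\]
The claim follows from $(X+Y)^p\le(1+\eps)X^p+C_\eps Y^p$ with $\eps$ small.
\end{proof}

\begin{remark}
The value $d=0$ is admissible for every $Q$. For $p=2$ and $k\to\infty$ it gives Moser's estimate for $\ln u$. Whether logarithmic estimates are available without an equation is asked in \cite{L} for De Giorgi classes; for quasi-minimizers the answer is yes. The number $\mathcal Q(d)$ is the best quasi-minimizing constant of $x^{(p-1)/d}$ on $(0,1)$, found in \cite{BB}. It also governs the elliptic boundary estimates in \cite{JB}. Power functions were used in \cite{BBM} to show that elliptic estimates of the type \eqref{power} fail when $d$ is too large.
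\end{remark}

\section{Local Boundedness and a Critical Mass Lemma}\label{S:3}
The two lemmas of this section are standard (cf.\ \cite{DB,DGV3}). We recall the iterations to show that they use only \eqref{dg}. They rely on the embedding
\begin{equation}\label{emb}
\iint|f|^{p\frac{N+2}N}\dd x\dd t\le C\Big(\iint|Df|^p\dd x\dd t\Big)\Big(\sup_t\int f^2\dd x\Big)^{\frac pN}
\end{equation}
for $f$ vanishing on the lateral boundary \cite[Chapter I, Proposition 3.1]{DB}. They also use that $Y_{n+1}\le Ab^nY_n^{1+p/N}$ implies $Y_n\to0$ when $AY_0^{p/N}\le b^{-N/p}$.

\begin{lemma}\label{L:bd}
If $p>\frac{2N}{N+2}$, the members of $\DG_p(E,\gamma)$ are locally bounded.
\end{lemma}
\begin{proof}
Let $m=\max\{2,p\}$ and $q=p\frac{N+2}N>m$. Take cylinders $Z_n\Subset E$ with a common vertex, whose radii and lengths are fixed multiples of $1+2^{-n}$. For $k\ge1$ put $v_n=(u-k(1-2^{-n}))_+$ and $Y_n=\iint_{Z_n}v_n^m$. Since $v_n\ge k2^{-n-1}$ on $[v_{n+1}>0]$, we have $v_{n+1}^2+v_{n+1}^p\le Cb^nv_n^m$. Thus \eqref{dg} and \eqref{emb} give
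\[
Y_{n+2}\le\Big(\frac{2^{n+2}}k\Big)^{q-m}\iint_{Z_{n+2}}v_{n+1}^q\le Cb^nk^{m-q}Y_n^{1+\frac pN},
\]
with $C$ and $b$ independent of $k$. For large $k$ we get $Y_{2n}\to0$. The same applies to $-u$.
\end{proof}

\begin{lemma}\label{L:crit}
Let $u\in\DG_p^\pm$, $\vartheta>0$ and $a\in(0,1)$. Suppose that $v=(u-k)_\pm\le M$ in $Z=K_{2\rho}(y)\times[s-\vartheta\theta,s]$.
\begin{enumerate}
\item[(i)] There is $\nu>0$, depending on the data, $a$ and $\vartheta$, such that $|[v>0]\cap Z|\le\nu|Z|$ implies $v(\cdot,s)\le aM$ in $K_\rho(y)$.
\item[(ii)] There is $\vartheta_0>0$, depending on the data, such that if $\vartheta\le\vartheta_0$ and $v$ vanishes on the bottom of $Z$, then $v(\cdot,s)\le M/2$ in $K_\rho(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{scal}, assume $M=\rho=1$ and $(y,s)=(0,0)$. Put
\[
v_n=(v-a(1-2^{-n}))_+,\quad Z_n=K_{1+2^{-n}}\times[-\tfrac12\vartheta(1+2^{-n}),0],\quad Y_n=|[v_n>0]\cap Z_n| .
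\]
On the cylinder halfway between $Z_{n+1}$ and $Z_n$, inequality \eqref{dg} bounds $\sup_t\int v_n^2$ and $\iint|Dv_n|^p$ by $Cb^nY_n$. Then \eqref{emb} gives $Y_{n+1}\le Cb^nY_n^{1+p/N}$, with a larger $b$. This proves (i). For (ii), take $a=\frac12$ and keep the time interval $[-\vartheta,0]$ fixed. No cutoff in time is needed, so $C$ is independent of $\vartheta$, while $Y_0\le\vartheta|K_2|$.
\end{proof}

\section{Time Propagation and Expansion of Positivity}\label{S:4}
In this section $u\in\DG_p^-$. In each statement it suffices that $u$ is non-negative and satisfies \eqref{dg} on the indicated cube and for the times involved.

\begin{lemma}\label{L:prop}
For $\alpha\in(0,1]$ there are $\delta,\eps\in(0,1)$ with the following property. If $u\ge0$ on $K_{2\rho}$ and $|[u(\cdot,0)\ge M]\cap K_\rho|\ge\alpha|K_\rho|$, then
\[
|[u(\cdot,t)\ge\eps M]\cap K_{2\rho}|\ge\tfrac12\alpha|K_\rho|\qquad\text{for }0\le t\le\delta\theta .
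\]
\end{lemma}
\begin{proof}
Let $M=\rho=1$, $\z=\min\{(2-|x|_\infty)_+,1\}$ and $g(z)=1-(1-z)_+^2$. By \eqref{dg},
\[
\int g(u(\cdot,t))\z^p\dd x\ge\alpha|K_1|-\gamma t|K_2| .
\]
Since $g(z)\le2\eps+\chi_{[z\ge\eps]}$, it suffices to take $(\gamma\delta+2\eps)2^N\le\alpha/2$.
\end{proof}

\begin{lemma}\label{L:some}
For $\alpha\in(0,1]$ there is an integer $J\ge1$ with the following property. Let $I$ be a closed interval of length $\max\{M^{2-p},(2^{-J}M)^{2-p}\}$. Suppose $u\ge0$ on $K_8$ and $|[u(\cdot,t)\ge M]\cap K_1|\ge\alpha|K_1|$ for all $t\in I$. Then $u(\cdot,t)\ge2^{-J-1}M$ in $K_2$ for some $t\in I$. If $p>2$, this holds at the right endpoint of $I$.
\end{lemma}
\begin{proof}
For $0\le j\le J$ let $k_j=2^{-j}M$ and $A_j=[u<k_j]\cap(K_4\times I)$. Since $k_j^2\le k_j^p|I|$, inequality \eqref{dg} gives $\iint_{A_j}|Du|^p\le Ck_j^p|I|$. De Giorgi's isoperimetric inequality \cite[Chapter I, Lemma 2.2]{DB} gives, for a.e.\ $t\in I$,
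\[
k_j|[u<k_{j+1}]\cap K_4|\le\frac C\alpha\int_{K_4\cap[k_{j+1}<u<k_j]}|Du|\dd x .
\]
Integrating in time and using H\"older's inequality, we get $|A_{j+1}|\le C|I|^{1/p}|A_j\setminus A_{j+1}|^{1-1/p}$. Raise this to the power $\frac p{p-1}$ and sum over $j$ to obtain $|A_J|\le CJ^{-(p-1)/p}|I|$.

At least half of $I$ is covered by non-overlapping subintervals of length $k_J^{2-p}$. Over one of them, $A_J$ has density at most $CJ^{-(p-1)/p}$. For large $J$, Lemma~\ref{L:crit}(i) applies there. If $p>2$, this subinterval is $I$ itself.
\end{proof}

\subsection{A Change of Variables}
The next lemma uses that the same cutoff appears at both times in \eqref{dg}.

\begin{lemma}\label{L:change}
Let $u\ge0$, and let $k(t)>0$ be smooth and non-increasing. Define $\tau$ by $\mathrm d\tau=k^{p-2}\dd t$. Then $w(x,\tau)=u(x,t)/k(t)$ belongs to $\DG_p^-$ with the same $\gamma$.
\end{lemma}
\begin{proof}
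Only levels $h>0$ matter. Take a partition $\{t_i\}$ of a time interval and put $k_i=k(t_i)$. Apply \eqref{dg} on $[t_i,t_{i+1}]$ at the level $hk_i$ and divide by $k_i^2$. With $v_i=(h-u/k_i)_+$, this reads
\[
\int v_i^2\z^p\dd x\Big|_{t_i}^{t_{i+1}}+\int_{t_i}^{t_{i+1}}\!\!\int\Big(\frac1\gamma|Dv_i|^p\z^p-\gamma v_i^p|D\z|^p\Big)k_i^{p-2}\dd x\dd t\le0 .
\]
Since $v_{i+1}\le v_i$, we may replace $v_i$ by $v_{i+1}$ at the time $t_{i+1}$. The first terms then telescope. Sum over $i$, let the mesh tend to zero, and use Fatou's lemma for the gradient term.
\end{proof}

\begin{proposition}\label{P:sing}
Let $p<2$, $\alpha\in(0,1]$ and $\vartheta>0$. Suppose $u\ge0$ on $K_{8\rho}$ and
\[
|[u(\cdot,t)\ge M]\cap K_\rho|\ge\alpha|K_\rho|\qquad\text{for }-\vartheta\theta\le t\le0 .
\]
Then $u(\cdot,0)\ge\eta M$ in $K_\rho$, where $\eta>0$ depends on the data, $\alpha$ and $\vartheta$.
\end{proposition}
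\begin{proof}
Let $M=\rho=1$. Put $A=\vartheta_0^{-1/(2-p)}$, $L=2^{J+1}A$ and $t_0=\min\{\vartheta,L^{p-2}\}$. Use Lemma~\ref{L:change} on $[-t_0,0)$ with $k(t)=|t|^{1/(2-p)}$, so that $\tau=-\ln|t|$ runs over a half-line. We have $w\ge L$ wherever $u\ge1$. Lemma~\ref{L:some}, applied to $w$ at the level $L$, gives $t_*\in[t_0\exp(-L^{2-p}),t_0]$ such that
\[
u(\cdot,-t_*)\ge M_*:=At_*^{1/(2-p)}\quad\text{in }K_2 .
\]
Since $\vartheta_0M_*^{2-p}=t_*$, Lemma~\ref{L:crit}(ii) gives $u(\cdot,0)\ge M_*/2$ in $K_1$.
\end{proof}

\begin{proposition}\label{P:deg}
Let $p>2$ and $\alpha\in(0,1]$. Suppose $u\ge0$ on $K_{16\rho}$ and $|[u(\cdot,0)\ge M]\cap K_\rho|\ge\alpha|K_\rho|$. Then
\[
u(\cdot,t)\ge\eta\,(\rho^p/t)^{\frac1{p-2}}\quad\text{in }K_{2\rho}\quad\text{for all }t\ge b\theta,
\]
where $b,\eta>0$ depend on the data and $\alpha$.
\end{proposition}
\begin{proof}
Let $M=1$ and $\rho=\frac12$. For $t\ge\delta$ put $k(t)=(\delta/t)^{1/(p-2)}\le1$. Lemma~\ref{L:prop} at the level $k(t)$ gives $|[u(\cdot,t)\ge\eps k(t)]\cap K_1|\ge\frac12\alpha|K_{1/2}|$. In Lemma~\ref{L:change} the new time $\tau=\delta\ln t$ runs over a half-line. Hence Lemma~\ref{L:some} applies to $w$ at the level $\eps$. It gives $u(\cdot,b)\ge c$ in $K_2$, where $b$ and $c$ depend on the data and $\alpha$. For $t>b$, apply this conclusion with the smaller level $M=(b/t)^{1/(p-2)}$.
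\end{proof}

\section{H\"older Continuity for Functions in $\DG_p$}\label{S:5}
\begin{theorem}\label{T:holder}
Let $1<p<\infty$. Every locally bounded $u\in\DG_p(E,\gamma)$ has a locally H\"older continuous representative, with an exponent depending only on the data. In particular, this holds for locally bounded quasi-minimizers.
\end{theorem}
\begin{proof}
For $p=2$ the class is contained in a class $\mathfrak B_2$ of \cite{L}, whose members are H\"older continuous by \cite[Theorem 5.1]{L}. Let $p\ne2$. Use Lemma~\ref{L:prop} and Proposition~\ref{P:sing} if $p<2$, and Proposition~\ref{P:deg} if $p>2$. They give $b>0$ and $\eta\in(0,1)$ with the following property. If $w\in\DG_p^-$ is non-negative in $K_{16\rho}\times[-b\theta,0]$ and $w(\cdot,-b\theta)\ge M$ on half of $K_\rho$, then $w\ge\eta M$ in $K_\rho\times[-b\theta/2,0]$.

Put $Z(\rho,M)=K_{16\rho}\times[-b\theta,0]$, and suppose $\mu\le u\le\mu+2M$ in this cylinder. The property above applies to $u-\mu$ or to $\mu+2M-u$. Hence the oscillation of $u$ in $K_\rho\times[-b\theta/2,0]$ is at most $2\sigma M$, where $\sigma=1-\eta/2$. This set contains $Z(\lambda\rho,\sigma M)$ for a small $\lambda$ depending on the data.

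By induction, the oscillation in $Z(\lambda^n\rho,\sigma^nM)$ is at most $2\sigma^nM$. The radii and the lengths of these cylinders are decreasing geometric sequences. The vertex is arbitrary, and the initial $\rho$ and $M$ can be chosen uniformly on compact sets. The theorem follows.
\end{proof}

\subsection{Classes Defined by Cubes}
In \cite{LSU,L} the classes are defined by concentric cubes. The corresponding inequality here is
\begin{equation}\label{cube}
\begin{aligned}
\int_{K_\rho(y)}v^2(\cdot,t_2)\dd x&+\frac1\gamma\int_{t_1}^{t_2}\!\!\int_{K_\rho(y)}|Dv|^p\dd x\dd t\\
&\le\int_{K_R(y)}v^2(\cdot,t_1)\dd x+\frac\gamma{(R-\rho)^p}\int_{t_1}^{t_2}\!\!\int_{K_R(y)}v^p\dd x\dd t
\end{aligned}
\end{equation}
for all $v=(u-k)_\pm$, $y$, $\rho<R$ and $t_1<t_2$. It contains the analogue of \cite[(1.2)]{L}, and averaging in $t_1$ gives the analogue of \cite[(1.1)]{L}. The next example shows that Proposition~\ref{P:member} cannot be replaced by an estimate of this form.

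\begin{proposition}
Let $1<p<2$ and $U(\xi)=\int_0^\xi(1+z^2)^{-1/(2-p)}\dd z$. The bounded function $u(x,t)=U(x_1|t|^{-1/p})$ satisfies \eqref{space} and \eqref{cube} in $\rr^N\times\rr$ for some $\gamma=\gamma(p)$. It is discontinuous, since $u(x,0)=U(\infty)\operatorname{sign}x_1$.
\end{proposition}
\begin{proof}
We may assume $N=1$. Since $\int_\rr u_x^p\dd x=C|t|^{1/p-1}$, condition \eqref{space} holds. A direct computation gives
\[
u_t=\tfrac{2-p}{2p(p-1)}(\operatorname{sign}t)\,(u_x^{p-1})_x\qquad\text{for }t\ne0 .
\]
As $U$ is odd, it suffices to treat $v=(u-k)_+$ with $k<U(\infty)$. Put
\[
\xi_k=U^{-1}(k_+),\qquad H=(1+\xi_k)^{-\frac p{2-p}},\qquad\ell(t)=(1+\xi_k)(-t)_+^{1/p}.
\]
For $t<0$ we have $|x|\ge\xi_k|t|^{1/p}$ on $[v>0]$. The formula for $U'$ then gives
\begin{equation}\label{layer}
v_x\le\frac{CH\ell}{(\ell+|x|)^2},\qquad v\ge cH\ \text{ for }x\ge2\ell,\qquad|\ell'|=\frac1pH^{p-2}\ell^{1-p}.
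\end{equation}
Let $\sigma=(R-\rho)/5$, and let $\eps\in(0,\frac12)$ be a constant to be chosen. We use the shrinking cutoff
\[
\z(x,t)=\min\Big\{\frac{(b(t)-|x-y|)_+}\sigma,1\Big\},\qquad b(t)=\rho+\sigma+\min\{\ell(t)/\eps,\sigma\}.
\]
It equals $1$ on $K_\rho(y)$ and vanishes outside $K_{\rho+2\sigma}(y)$. So it is enough to prove
\begin{equation}\label{goal}
\frac{\mathrm d}{\mathrm dt}\int v^2\z^p\dd x+c\int v_x^p\z^p\dd x\le CP,\qquad P=\sigma^{-p}\int_{K_R(y)}v^p\dd x .
\end{equation}
For $t>0$ this is the usual energy estimate. For $t<0$, the equation and Young's inequality bound the left-hand side by
\begin{equation}\label{three}
C\int v_x^p\z^p\dd x+CP-|b'|\int v^2|(\z^p)_x|\dd x .
\end{equation}

Split $[v\z>0]$ into the set $S_1$ where $|t|^{1/p}+|x|\ge\eps\sigma$ and its complement $S_2$. For $x\in S_1$ we have $v_x\ge c_\eps v_x(x)$ on $[x,x+\sigma]$. Thus $v_x(x)\le C_\eps v(x+\sigma)/\sigma$, and $S_1$ contributes at most $C_\eps P$ to \eqref{three}.

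Suppose $S_2\ne\emptyset$. Then $\ell<\eps\sigma$ and $(\sigma,2\sigma)\subset K_R(y)$, so $P\ge cH^p\sigma^{1-p}$. By \eqref{layer} and $\z(x)\le\z(2\ell)+(|x|+2\ell)/\sigma$,
\[
\int_{S_2}v_x^p\z^p\dd x\le CH^p\ell^{1-p}\z^p(2\ell)+CP .
\]
On the other hand, $|b'|=|\ell'|/\eps$, and integration over $x>2\ell$ gives
\[
|b'|\int v^2|(\z^p)_x|\dd x\ge\frac c\eps H^p\ell^{1-p}\z^p(2\ell).
\]
The constants in the last two displays do not depend on $\eps$. Choosing $\eps=\eps(p)$ small proves \eqref{goal}.
\end{proof}

\section{Harnack's Inequalities}\label{S:6}
We say that a family of functions satisfies the \emph{intrinsic Harnack inequality} if there are constants $C,\Lambda\ge1$ and $c\in(0,\Lambda]$ such that every continuous, non-negative member satisfies
\begin{equation}\label{H}
u(y,s)\le C\inf_{K_\rho(y)}u(\cdot,s+c\theta),\qquad\theta=u(y,s)^{2-p}\rho^p,
\end{equation}
whenever $u(y,s)>0$ and $K_{\Lambda\rho}(y)\times[s-\Lambda\theta,s+\Lambda\theta]\Subset E$. The constants must not depend on $E$. In all cases where we prove \eqref{H}, continuity is automatic by Lemma~\ref{L:bd} and Theorem~\ref{T:holder}.

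\begin{theorem}\label{T:deg}
If $p\ge2$, the intrinsic Harnack inequality holds in $\DG_p(E,\gamma)$ for every $\gamma$. Hence it holds for $Q$-quasi-minimizers for every $Q$.
\end{theorem}

\begin{theorem}\label{T:sing}
Let $1<p<2$ and $Q\ge1$. The intrinsic Harnack inequality holds for $Q$-quasi-minimizers if and only if $Q<Q_*$. In that case, the time $s+c\theta$ in \eqref{H} may be replaced by any $t$ with $|t-s|\le c\theta$.
\end{theorem}

Together with Proposition~\ref{P:member}, these theorems give the following.

\begin{corollary}
Let $N\ge2$. The intrinsic Harnack inequality holds in $\DG_p(E,\gamma)$ for every $\gamma$ if and only if $p\ge2$.
\end{corollary}

Both proofs start with the Krylov--Safonov choice of a point, as in \cite{DGV1}.

\begin{lemma}\label{L:point}
Let $\beta>0$ and $\kappa=p+\beta(p-2)>0$. Let $u\in\DG_p^+$ be continuous, with $K_1\times[-1,0]\Subset E$ and $u(0,0)\ge1$. Then there are $h\in(0,1]$, a cube $K_{h/2}(y)\subset K_1$ and $s\in[-1,0]$ such that
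\[
|[u(\cdot,s)>\tfrac12h^{-\beta}]\cap K_{h/2}(y)|\ge\nu|K_{h/2}|,
\]
where $\nu>0$ depends on the data and $\beta$.
\end{lemma}
\begin{proof}
Put $Z_h=\{|x|_\infty\le1-h\}\times[h^\kappa-1,0]$. Let $h\in(0,1]$ be the smallest number with $\max_{Z_h}u\ge h^{-\beta}=:M$, and let the maximum be attained at $(y,s_0)$. Then $u\le2^\beta M$ in
\[
K_{h/2}(y)\times[s_0-(1-2^{-\kappa})h^\kappa,s_0]\subset Z_{h/2},
\]
and $h^\kappa=M^{2-p}h^p$. If $[u>M/2]$ had small density in this cylinder, Lemma~\ref{L:crit}(i) with $a=2^{-\beta-2}$ would give $u(y,s_0)\le\frac34M$. So the density exceeds some $\nu$, and it does so on some time slice.
\end{proof}

\subsection{Proof of Theorem~\ref{T:deg}}
For $p=2$, inequality \eqref{H} is known in the larger class $\mathfrak B_2$ (cf.\ \cite{GV} and \cite[Theorem 6.1]{L}). Let $p>2$, and normalize $(y,s)=(0,0)$, $u(0,0)=1$, $\rho=1$. Proposition~\ref{P:deg} with $\alpha=1$ gives $\beta>0$ such that $u\ge M$ on a cube of radius $R$ implies $u\ge2^{-\beta}M$ on the doubled cube, after the time $bM^{2-p}R^p$.

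Apply Lemma~\ref{L:point} with this $\beta$, and then Proposition~\ref{P:deg} with $\alpha=\nu$. We obtain $u(\cdot,s_0)\ge ch^{-\beta}$ in $K_h(y)$, for some $y\in K_1$ and $-1\le s_0\le C$. Repeated doubling gives
\[
u(\cdot,s_n)\ge c(2^nh)^{-\beta}\ \text{ in }K_{2^nh}(y),\qquad s_{n+1}-s_n=C(2^nh)^\kappa .
\]
Stop when $1\le2^nh<2$. Summing the geometric series gives $s_n\le C$. One more use of Proposition~\ref{P:deg} yields $u(\cdot,T)\ge c$ in $K_2(y)\supset K_1$, where $T$ depends only on the data. The argument takes place in $K_{33}\times[-1,T]$. \qed

\subsection{A Weak Harnack Inequality for $p<2$}
Let $p<2$ and $Q<Q_*$. Fix $d$ with $\max\{0,d_*\}<d<p-1$ and $Q<\mathcal Q(d)$, and put $r=2-p+d\in(0,1)$. The condition $d>d_*$ can be written in two equivalent ways:
\begin{equation}\label{super}
N(2-p)<pr,\qquad\text{that is,}\qquad r(N-p)<dN .
\end{equation}

\begin{theorem}\label{T:weak}
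There is $\delta\in(0,1)$, and for each $\vartheta\in(0,\delta)$ there is $\eta>0$, with the following property. Let $u\ge0$ be a $Q$-quasi-minimizer and $M>0$. Suppose $K_{24\rho}(y)\times[s,s+\delta\theta]\Subset E$ and
\[
\int_{K_\rho(y)}u^r(\cdot,s)\dd x\ge M^r|K_\rho| .
\]
Then $u\ge\eta M$ in $K_\rho(y)\times[s+\vartheta\theta,s+\delta\theta]$. The constants depend only on the data and $d$, and $\eta$ also on $\vartheta$.
\end{theorem}

The hypothesis allows $u^r$ to be concentrated on an arbitrarily small set. The proof shows that a fixed part of its integral survives truncation at a level which decreases in time.

\begin{proof}
Normalize $M=\rho=1$ and $(y,s)=(0,0)$. Replacing $u$ by $u+\eps$ and letting $\eps\to0$ at the end, we may assume $\inf u>0$. Write $u_k=\min\{u,k\}$. The function $F_k$ of Proposition~\ref{P:power} has the primitive
\[
G_k(u)=k^r\Big[\frac{(u_k/k)^r}r-\frac{(u_k/k)^{\omega+1}}{\omega+1}\Big].
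\]
By \eqref{super} we can choose $q>1$ such that $b:=dq\in(r,1]$ and $W^{1,p}_0(K_3)$ embeds in $L^{pq}(K_3)$. With $c_0=\frac1r-1>0$ we then have
\begin{equation}\label{G}
c_0u_k^r\le G_k(u)\le\frac{u_k^r}r,\qquad
k\,\partial_kG_k(u)=\Big(1-\frac r{\omega+1}\Big)k^r\Big(\frac{u_k}k\Big)^{\omega+1}\le k^{r-b}u_k^b\le u_k^r .
\end{equation}

For $0<t\le1$ set
\[
\psi=(2+t-|x|_\infty)_+,\qquad\z^p=\psi^L,\qquad k=k(t)=At^{-B},
\]
where
\[
L=\frac{pr}{2-p},\qquad B=\frac{L(q-1)+q}{b-r}.
\]
The number $A\ge1$ will be chosen below, and until then no constant depends on it. Define
\[
Y(t)=\int G_k(u)\psi^L\dd x,\qquad W(t)=\int u_k^b\,\psi^{Lq}\dd x .
\]
Since $|D\z|^p\le C\z^{pd/r}$, H\"older's inequality and \eqref{G} give $\int u_k^d|D\z|^p\dd x\le CY^{d/r}$. Sobolev's inequality for $u_k^{d/p}\z$ gives
\[
W^{1/q}\le C\int_{[u<k]}u^{d-p}|Du|^p\z^p\dd x+CY^{d/r}.
\]
By \eqref{chain} and \eqref{power}, $Y$ is locally absolutely continuous and
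\begin{equation}\label{ode}
Y'\ge cW^{1/q}-CY^{d/r}+\int_{[\psi>0]}\Big(\frac L\psi G_k(u)-\frac Bt\,k\,\partial_kG_k(u)\Big)\psi^L\dd x .
\end{equation}

By \eqref{G}, the last integrand is non-negative where $\psi\le c_0Lt/B$. So the last integral is at least $-BX/t$, where
\[
X=\int_{[\psi>c_0Lt/B]}k^{r-b}u_k^b\,\psi^L\dd x .
\]
We have the two bounds
\[
X\le Y/c_0,\qquad X\le Ck^{r-b}t^{-L(q-1)}W=CA^{r-b}t^qW .
\]
If $Y\le c_0$, then $X\le1$, and hence $X\le X^{1/q}\le CA^{(r-b)/q}\,t\,W^{1/q}$. Since $b>r$, we can fix $A$ so large that $BX/t$ is absorbed by the first term on the right of \eqref{ode}. Thus
\[
Y'\ge-C_1\quad\text{for a.e.\ $t$ such that }Y(t)\le c_0 .
\]
As $t\downarrow0$ we have $k(t)\to\infty$, and $\psi\ge1$ on $K_1$. By \eqref{space} and \eqref{G}, it follows that $\liminf_{t\downarrow0}Y(t)\ge c_0|K_1|>c_0$. Therefore $Y\ge c_0/2$ on $(0,\delta]$, where $\delta=\frac12\min\{1,c_0/C_1\}$.

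By \eqref{G} again, $\int_{K_3}u_k^r\dd x\ge2\eps_0^r|K_3|$ on $(0,\delta]$, for a constant $\eps_0>0$. Hence
\[
|[u(\cdot,t)\ge\eps_0]\cap K_3|\ge\Big(\frac{\eps_0}{k(\vartheta/2)}\Big)^r|K_3|\qquad\text{for }\vartheta/2\le t\le\delta .
\]
Proposition~\ref{P:sing}, applied on $[t-\vartheta/2,t]$ for each $t\in[\vartheta,\delta]$, completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:sing}: the Case $Q<Q_*$}
Suppose $u\ge0$ and $u(0,0)\ge1$. By \eqref{super}, Lemma~\ref{L:point} applies with $\beta=N/r$. We use it on $K_R\times[-R^p,0]$ for $R\in(0,1]$, after the scaling \eqref{scal} with $M=1$. Since $h^{N-2\beta}\ge h^{N-r\beta}=1$, there is $s_R\in[-R^p,0]$ with
\begin{equation}\label{mass}
\int_{K_R}u^r(\cdot,s_R)\dd x\ge cR^N,\qquad\int_{K_R}u^2(\cdot,s_R)\dd x\ge cR^N .
\end{equation}
Apply Theorem~\ref{T:weak} on $K_1$ at the time $s_R$, with $M=cR^{N/r}\le1$. By \eqref{super} we can fix $R$ so small that $\delta M^{2-p}\ge2R^p$. Put $c_1=R^p$. Then $u\ge\eta(\vartheta)>0$ in $K_1\times[\vartheta,c_1]$ for every $\vartheta\in(0,c_1)$. In scaled form,
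\begin{equation}\label{fw}
u(y,s)\ge M\quad\Longrightarrow\quad u\ge\eta(\vartheta)M\ \text{ in }K_\rho(y)\times[s+\vartheta\theta,s+c_1\theta],
\end{equation}
provided $K_{24\rho}(y)\times[s-\theta,s+\theta]\Subset E$. This proves \eqref{H}.

To reach earlier times, let $u(0,0)=1$ and let $R$ be a new small radius. Put
\[
\z=\min\{(2-|x|_\infty)_+,1\}^{2/(2-p)},\qquad V(t)=\int u^2\z^p\dd x .
\]
Then $|D\z|^p\le C\z^{p^2/2}$. So \eqref{dg} with $k=0$ and H\"older's inequality give $V'\le CV^{p/2}$ in integrated form. With $s_1=-2R^p$, it follows that
\[
V(s_R)^{\frac{2-p}2}\le V(s_1)^{\frac{2-p}2}+CR^p .
\]
Since $N(2-p)/2<p$, the second bound in \eqref{mass} gives $V(s_1)\ge cR^N$ for small $R$. Hence $u(y,s_1)\ge M_1:=cR^{N/2}$ at some $y\in K_2$. Fix $R$ so small that also $M_1\le1$ and $c_1M_1^{2-p}\ge3R^p$. Then \eqref{fw} at $(y,s_1)$ with $\rho=3$ gives $u\ge c$ in $K_1\times[-R^p,R^p]$. Scaling back proves the last assertion of the theorem, with $\Lambda=100$. \qed

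\subsection{Proof of Theorem~\ref{T:sing}: the Case $Q\ge Q_*$}
Here $N\ge2$. Put $\beta=p/(2-p)$. We construct a positive $Q_*$-quasi-minimizer in all of $\rr^N\times\rr$ of the form
\begin{equation}\label{ss}
u(x,t)=e^{-\beta t}U(e^{-t}|x|),\qquad U(0)=1 .
\end{equation}
It is then a $Q$-quasi-minimizer for every $Q\ge Q_*$. At the origin, \eqref{H} would give $1\le C\exp(-\beta c\rho^p)$ for all $\rho>0$, which is impossible.

Let $a=\min\{1,d_*/(p-1)\}$ and $\mu=Q_*a^{p-1}$. By the definition of $Q_*$,
\begin{equation}\label{id}
Q_*a^{p-1}\big(p-(p-1)a\big)=1 .
\end{equation}

\subsubsection{The profile}
Write $W=\beta U+\xi U'$ and, where $U'\le0$, $J=\xi^{N-1}|U'|^{p-1}$. The function \eqref{ss} solves $u_t=\mu\Delta_pu$ where
\begin{equation}\label{prof}
\mu J'=\xi^{N-1}W .
\end{equation}
Near $\xi=0$, a solution is obtained by applying the contraction principle, in a small neighborhood of $U\equiv1$, to
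\[
U(\xi)=1-\int_0^\xi\big(z^{1-N}J(z)\big)^{\frac1{p-1}}\dd z,\qquad
\mu J(\xi)=\xi^NU(\xi)+(\beta-N)\int_0^\xi z^{N-1}U(z)\dd z .
\]
We have $W(0)=\beta>0$. As long as $W>0$, both $J$ and $\xi^\beta U$ increase. Thus $U'<0$, $0<U<1$ and $\mu J'\le\beta\xi^{N-1}$. The solution therefore continues up to the first zero $\xi_0\in(0,\infty]$ of $W$.

Suppose $\xi_0<\infty$. At $\xi_0$ we have $J'=0$, that is, $(p-1)\xi U''=-(N-1)U'$. Hence
\[
0\ge W'(\xi_0)=\Big(\beta-\frac{N-p}{p-1}\Big)U'(\xi_0).
\]
Since $d_*=(N-p)/\beta$, this forces $d_*\le p-1$, and so
\begin{equation}\label{ab}
a\beta=\frac{N-p}{p-1}.
\end{equation}
In this case we set $U(\xi)=U(\xi_0)(\xi_0/\xi)^\beta$ for $\xi\ge\xi_0$. The first derivatives match at $\xi_0$, and $W=0$ beyond it. In both cases $u$ is positive and of class $C^1$.

\subsubsection{Verification of \eqref{qm}}
It suffices to show that for every $\vp\in C_0^\infty(\rr^N)$ and every $t$,
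\[
\int_{[\vp\ne0]}\big(Q_*|Du+D\vp|^p-|Du|^p+pu_t\vp\big)\dd x\ge0 .
\]
Indeed, the integrand equals $(Q_*-1)|Du|^p\ge0$ a.e.\ on $[\vp=0]$. By self-similarity we may take $t=0$, where $u_t=-W$. As in \cite{BB}, we discard the angular derivatives of $\vp$ and work on one ray. Let $(r_1,r_2)$ be a component of $[\vp\ne0]$ on this ray. Then $\vp(r_2)=0$, and either $\vp(r_1)=0$ or $r_1=0$. We must prove that
\[
\mathcal I:=\int_{r_1}^{r_2}\big(Q_*|U'+\vp'|^p-|U'|^p-pW\vp\big)\xi^{N-1}\dd\xi\ge0 .
\]

Let $r_0=\max\{r_1,\xi_0\}$, and define
\[
h(\xi)=a|U'(\xi)|\ \text{ for }\xi\le r_0,\qquad
h(\xi)=a|U'(r_0)|\,(r_0/\xi)^{\frac{N-1}{p-1}}\ \text{ for }\xi>r_0 .
\]
By \eqref{prof}, and since $W=0$ beyond $\xi_0$, we have
\[
(Q_*\xi^{N-1}h^{p-1})'=\xi^{N-1}W\quad\text{on }(r_1,r_2).
\]
Convexity gives $|U'+\vp'|^p\ge ph^{p-1}(|U'|-\vp')-(p-1)h^p$. We insert this in $\mathcal I$ and integrate the term with $\vp'$ by parts. The boundary terms vanish and the terms with $\vp$ cancel, so
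\[
\mathcal I\ge\int_{r_1}^{r_2}\Big(Q_*\big(ph^{p-1}|U'|-(p-1)h^p\big)-|U'|^p\Big)\xi^{N-1}\dd\xi .
\]
By \eqref{id}, the integrand vanishes for $\xi\le r_0$. It remains to consider $r_0<r_2$.

Substitute $z=(r_0/\xi)^{(N-p)/(p-1)}$, and let $z_2\in(0,1)$ correspond to $r_2$. By \eqref{ab}, we have $U=U(r_0)z^{1/a}$ and $h=U(r_0)|z'|$ for $\xi>r_0$. Moreover, $\xi^{N-1}|z'|^{p-1}$ is constant. Hence the remaining integral is a positive multiple of
\[
\int_{z_2}^1\Big[Q_*\Big(\frac paz^{\frac1a-1}-(p-1)\Big)-a^{-p}z^{p(\frac1a-1)}\Big]\dd z
=Q_*z_2\big(T^p-pT+p-1\big),\qquad T=z_2^{\frac1a-1},
\]
where we used \eqref{id} once more. This is non-negative by Young's inequality. \qed

\begin{remark}
For $p\le\frac{2N}{N+1}$ the function $u$ solves $u_t=\Delta_pu$, and the failure of \eqref{H} is classical (cf.\ \cite{DB,DGV3}). For $p>\frac{2N}{N+1}$ we have $\beta>N$, and the formula for $J$ gives $\mu|U'|^{p-1}\ge\xi U$ on $(0,\xi_0)$. Integrating, we find $U\le C\xi^{-\beta}$, so $u(x,t)\le C|x|^{-\beta}$ at all times. In this range, therefore, no other choice of the waiting time can restore \eqref{H} when $Q\ge Q_*$.
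\end{remark}

\begin{thebibliography}{99}
\bibitem{BB} A. Bj\"orn and J. Bj\"orn, Power-type quasiminimizers, \emph{Ann. Acad. Sci. Fenn. Math.} 36 (2011), 301--319.
\bibitem{BBM} A. Bj\"orn, J. Bj\"orn and N. Marola, BMO, integrability, Harnack and Caccioppoli inequalities for quasiminimizers, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010), 1489--1505.
\bibitem{JB} J. Bj\"orn, Sharp exponents and a Wiener type condition for boundary regularity of quasiminimizers, \emph{Adv. Math.} 301 (2016), 804--819.
\bibitem{DB} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, 1993.
\bibitem{DGV1} E. DiBenedetto, U. Gianazza and V. Vespri, Harnack estimates for quasi-linear degenerate parabolic differential equations, \emph{Acta Math.} 200 (2008), 181--209.
\bibitem{DGV2} E. DiBenedetto, U. Gianazza and V. Vespri, Forward, backward and elliptic Harnack inequalities for non-negative solutions to certain singular parabolic partial differential equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 9 (2010), 385--422.
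\bibitem{DGV3} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.
\bibitem{DT} E. DiBenedetto and N. S. Trudinger, Harnack inequalities for quasi-minima of variational integrals, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 295--308.
\bibitem{GV} U. Gianazza and V. Vespri, Parabolic De Giorgi classes of order $p$ and the Harnack inequality, \emph{Calc. Var. Partial Differential Equations} 26 (2006), 379--399.
\bibitem{GG} M. Giaquinta and E. Giusti, Quasi-minima, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 79--107.
\bibitem{KMMP} J. Kinnunen, N. Marola, M. Miranda Jr. and F. Paronetto, Harnack's inequality for parabolic De Giorgi classes in metric spaces, \emph{Adv. Differential Equations} 17 (2012), 801--832.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
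\bibitem{L} N. Liao, Remarks on parabolic De Giorgi classes, arXiv preprint, April 2020.
\bibitem{MS} M. Masson and J. Siljander, H\"older regularity for parabolic De Giorgi classes in metric measure spaces, \emph{Manuscripta Math.} 142 (2013), 187--214.
\bibitem{Wa} G. Wang, Harnack inequalities for functions in De Giorgi parabolic class, in \emph{Lecture Notes in Math.} 1306, Springer, 1988, 182--201.
\bibitem{Wi} W. Wieser, Parabolic $Q$-minima and minimal solutions to variational flow, \emph{Manuscripta Math.} 59 (1987), 63--107.
\bibitem{Z} S. Zhou, On the local behavior of parabolic $Q$-minima, \emph{J. Partial Differential Equations} 6 (1993), 255--272.
\end{thebibliography}
\end{document}
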